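\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\numberwithin{equation}{section}

\begin{document}

\title{Fibers of large Picard number in families of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The theorem below limits how far the Picard number can jump in a one
parameter family of K3 surfaces. By a family we mean a smooth projective
morphism to a smooth irreducible complex algebraic curve, which may be
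complete. Its generic Picard number is the least Picard number of a fiber.
It has \emph{no extra endomorphisms} if the rational transcendental lattice
of a very general fiber has only scalar Hodge endomorphisms.

\begin{theo}\label{k3}
In a non isotrivial family of K3 surfaces with generic Picard number
$\rho\le17$ and no extra endomorphisms, only finitely many fibers have
Picard number greater than $10+\rho/2$. If some fiber has Picard number at
least $19$, then only finitely many fibers have Picard number greater than
$\rho+1$.
\end{theo}

Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS} showed that
the Picard number must jump somewhere in a complete non isotrivial family,
and the jumps are in fact dense \cite{Og}. A jump by $k$ imposes $k$
conditions on a point of a curve, and the Zilber--Pink conjecture
\cite{Pink} predicts that there are only finitely many jumps by 2 or more.
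Theorem \ref{k3} proves this for the upper half of the possible jumps. It
proves it for all jumps as soon as one fiber has Picard number 19 or 20.

We will work with orthogonal Shimura varieties of any dimension. Let $L$ be
an integral lattice of signature $(n,2)$ with $n\ge3$, and let $M$ be the
Shimura variety of $GSpin(L)$ at some neat level. It has dimension $n$ and
is defined over $\Q$. It carries a variation of Hodge structure $V$ of
weight 0 with Hodge numbers $(1,n,1)$. For $x\in M(\C)$ we write $\Lambda_x$
for the positive definite lattice of integral Hodge classes in $V_x$, and
$r(x)$ for its rank. Thus $r(x)\ge k$ means that $x$ lies on a
Noether--Lefschetz cycle of codimension $k$.

\begin{defi}
A smooth irreducible curve $C$ with a morphism to $M_\C$ is \emph{generic}
if the monodromy of $V$ on $C$ is Zariski dense in $SO(L\otimes\C)$.
\end{defi}

By \cite{An92} this holds exactly when the morphism is not constant and its
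image lies in no proper special subvariety.

\begin{theo}\label{zp}
Let $C$ be a generic curve and let $y\in C$. Only finitely many $x\in C$
satisfy $r(x)\ge2$ and $r(x)+r(y)>n$. In particular only finitely many
$x\in C$ satisfy $r(x)>n/2$.
\end{theo}

Theorem \ref{k3} is a special case. Take $L$ to be the generic
transcendental lattice with the sign of its form changed, so that
$n=20-\rho$. The period map of a finite cover of the base lifts to $M$, and
the resulting curve is generic by \cite{Za} and \cite{An92}. The fiber at
$x$ has Picard number $\rho+r(x)$. This exceeds $10+\rho/2$ when $r(x)>n/2$,
and it is at least 19 when $r(x)\ge n-1$.

Most of the work goes into the following bound, from which we deduce theorem
\ref{zp} at the end of section 3.

\begin{theo}\label{ht}
Let $C\to M$ be a generic curve defined over a number field $K$, let $h$ be
an ample Weil height on its completion, and let $y\in C(\Qb)$ have
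$r(y)\ge2$. There is a constant $c$ such that
$$
h(x)\le c\,[K(x):K]^c\quad\text{and}\quad \det\Lambda_x\le c\,[K(x):K]^c
$$
for all $x\in C(\Qb)$ with $r(x)\ge2$ and $r(x)+r(y)>n$.
\end{theo}

The idea of the proof is as follows. The height of $x$ is a sum over the
places where $x$ is close to $y$. At such a place a class in $\Lambda_x$ can
be transported to $y$ and paired with a class in $\Lambda_y$, and the result
is rational. It is therefore fixed by Frobenius, which gives a linear
relation among values of solutions of the Gauss--Manin connection. There are
few such relations, and section 2 shows that each nontrivial one accounts
for only a small part of the height. When the relation is trivial, Frobenius
fixes a hyperplane of $V$, and we show that this cannot happen.

The case $r(x)=n$ of theorem \ref{zp} follows from the Andr\'e--Oort theorem
\cite{Ts}. For the Siegel threefold, where $n=3$, it was proved by Daw and
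Orr for curves with a totally degenerate fiber \cite{DO}, and recently for
all curves over $\Qb$ in two preprints of OpenAI \cite{O1,O2}. Papas
\cite{Pa} has since adapted that method to a product of three modular
curves. We know of no earlier result for arbitrary generic curves with
$n>3$ and $r(x)<n$. Results that need a degeneration, such as those of
\cite{DO}, do not apply to complete families.

We do not prove the whole Zilber--Pink prediction. Jumps with
$2\le r(x)\le n/2$ are not covered unless the curve has a suitable point
$y$. Section 4 explains why the method stops there, gives some applications,
and shows that neither the bound on $\rho$ nor the condition on
endomorphisms can simply be dropped from theorem \ref{k3}.

\medskip\noindent
{\bf Sources of the method.} Bounding heights through relations between
periods is the method of Bombieri \cite{Bo} and Andr\'e \cite{An89}. Daw,
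Orr and Papas \cite{DOP} applied it to unlikely intersections with a smooth
special fiber as center. Three ideas are taken from \cite{O1,O2}: comparing
a relation with its Frobenius conjugate, isolating finitely many isogeny
correspondences, and prescribing a degenerate position modulo an auxiliary
prime. The final count follows the strategy of Pila and Zannier in the form
used in \cite{O1}. The new parts are the treatment of Frobenius and of bad
reduction in arbitrary rank, and a short proof by Wronskians of the two
variable estimate, which replaces the interpolation theorem of \cite{O1,O2}.
No result of these preprints is assumed.

\section{Linear relations between horizontal sections}

In this section we bound the part of a height that can come from places
where one linear relation holds. Heights of tuples and polynomials are
absolute logarithmic affine heights. By a \emph{place} of a number field $F$
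we mean an embedding $\iota:F\to\Qb_p$ for some $p\le\infty$, where
$\Qb_\infty=\C$. When we enlarge $F$ we replace a set of places by the set
of all their extensions.

\begin{defi}
A \emph{chart} consists of the following data over $\Qb$: a smooth
irreducible closed curve $C\subset\mathbb A^e$; a point $y\in C$; a regular
function $t$ with $t(y)=0$ and $dt$ nowhere zero; and a connection on the
trivial bundle of rank $n+2$ which preserves the standard quadratic form and
has Zariski dense monodromy in $SO_{n+2}$.
\end{defi}

Let $z(t)$ be the Taylor expansion of the coordinates of $C$ at $y$, and let
$Y(t)$ be the matrix of parallel transport from $y$ to $z(t)$. For almost
all $p$ their $j$th coefficients become $p$-integral on multiplication by
$j!$. So there are radii $\eta_p<1$ and constants $c_p\ge1$ such that $z$,
$Y$ and $Y^{-1}$ are bounded by $c_p$ on the disc $|t|<\eta_p$ at every place
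over $p$. For almost all $p$ we take $\eta_p=p^{-1/(p-1)}$ and $c_p=1$. We
are free to decrease finitely many of the $\eta_p$.

We say that $x$ is \emph{near} $y$ at a place if $x=z(t)$ there with
$|t|\le\eta_p^2$. If $x\ne y$ and $S$ is a set of such places, we put
$$
m(S)=\frac1{[F:\Q]}\sum_{\iota\in S}\log\frac1{|t(x)|_\iota}.
$$
If $S$ consists of all the places where $x$ is near $y$, and $x$ has degree
$d$, then
\begin{equation}\label{total}
m(S)\ge h_{[y]}(x)-O(\log 2d),
\end{equation}
where $h_{[y]}$ is the height attached to the divisor $y$ on the completion
of $C$. Indeed, for almost all $p$ the local height is $\log1/|t(x)|$ if $x$
and $y$ have the same reduction, and is 0 otherwise. If they have the same
reduction but $x$ is not near $y$, then the ramification index is at least
$(p-1)/2$, so $p=O(d)$, and the local height is at most $2\log p/(p-1)$. The
finitely many other $p$ cause a bounded error.

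Now fix $b$ charts, where $b$ is 1 or 2, and an integer $k_i\in\{1,2\}$ for
each. Let $B$ be the product of the curves, let $y=(y_i)$, and let
$G=SO_{n+2}^b$. Let $O$ be the product of the varieties of orthonormal
$k_i$-tuples of vectors. The group $G$ acts transitively on $O$, and
$Y=(Y_i(t_i))$ takes values in $G$. We define $m(S)$ using
$|t|=\max|t_i|$. The monodromy of a curve in $B$ means that of its
normalization.

\begin{theo}\label{gcd}
There is a constant $c$ with the following property. Let $x\in B(\Qb)$ have
$x_i\ne y_i$ for each $i$, let $v\in O(\Qb)$, and let $P$ be a polynomial
over $\Qb$ of degree at most $1$ which is not identically zero on $O$. If
$b=2$, assume that every irreducible curve over $\Qb$ through $x$ and $y$
has Zariski dense monodromy in $G$. Let $S$ be a set of places at which each
$x_i$ is near $y_i$ and $P(Y(t(x))^{-1}v)=0$. Then for every integer
$\lambda\ge2$,
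$$
m(S)\le \frac c\lambda\bigl(h(x)+h(v)\bigr)+\lambda^c\bigl(1+h(P)\bigr).
$$
\end{theo}

{\bf Proof.} Call a polynomial or a subvariety \emph{small} if it has degree
at most $\lambda^{O(1)}$ and height at most $\lambda^{O(1)}(1+h(P))$. By the
arithmetic B\'ezout theorem \cite{BGS}, the components of the intersection
of a small variety with a small hypersurface are small. A small variety is
cut out by small polynomials, which one obtains from its Chow form.

We first construct an auxiliary function. Let $W_N$ be the space of
functions on $O$ given by polynomials of degree at most $N$, and put
$R=\dim W_N$. Then $R\ge N$, and $R$ is a polynomial in $N$ for large $N$.
As $O$ is irreducible, $W_N/PW_{N-1}$ has dimension $O(R/N)$. We look for a
nonzero polynomial $s(t,u)$, of degree at most $R$ in each $t_i$ and with
coefficients in $W_N$, such that all terms of $s(t,Y(t)u)$ of total degree
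less than $(\lambda+3)R$ in $t$ have coefficients in $PW_{N-1}$. There are
$(R+1)^bR$ unknowns and $O((\lambda+3)^bR^{b+1}/N)$ linear conditions. So
there is a solution if $N$ is a large constant times $\lambda^b$. The
conditions form a linear system of size $\lambda^{O(1)}$ and height
$\lambda^{O(1)}(1+h(P))$, so by Cramer's rule we can take $s$ to be small.

Regard $s$ as a function on $B\times O$. The connection lifts
$\partial/\partial t_i$ to a vector field $\partial_i$ on $B\times O$ which
preserves the functions of degree at most $N$ on $O$. Let $f=\partial^ks$,
where $k$ is a multi-index with $|k|\le3R$. Then $f$ is small, of degree
$O(R)$ in the coordinates of $B$ and at most $N$ in those of $O$. If
$P(u)=0$, then
$$
f(z(t),Y(t)u)=(\partial/\partial t)^k\,s(t,Y(t)u)
$$
vanishes to order at least $\lambda R$ at $t=0$. At a place of $S$ we take
$u=Y(t(x))^{-1}v$ and apply the Schwarz lemma on the polydisc of radius
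$\eta_p$. Since $|t(x)|/\eta_p\le|t(x)|^{1/2}$, this gives
$$
|f(x,v)|\le c_p^{O(R)}\,\|f\|\max(1,|v|)^N\,|t(x)|^{\lambda R/2}.
$$
Here $\|f\|$ is the maximum of the absolute values of the coefficients, or
their sum if $p=\infty$. At all other places we use the trivial bound
$\|f\|\max(1,|x|)^{O(R)}\max(1,|v|)^N$. If $f(x,v)\ne0$, the product formula
gives
$$
\tfrac12\lambda R\,m(S)\le O(R)\bigl(h(x)+h(v)\bigr)
+\lambda^{O(1)}\bigl(1+h(P)\bigr),
$$
as required. So we may assume that $\partial^ks(x,v)=0$ for all $|k|\le3R$.

Let $Z\subset B$ be a small irreducible variety of positive dimension
through $x$, with dense monodromy. We claim that $x$ lies on a small proper
subvariety of $Z$. View the $\partial^ks$ as sections of the bundle
$B\times W_N$ with its induced connection. Let $\mathcal F_j$ be the span,
over the function field of $Z$, of the restrictions of those with $|k|\le j$.
As $t$ is \'etale and $s$ has degree at most $2R$ in $t$, the section $s$
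vanishes to order at most $2R$ at any point. Hence $\mathcal F_{2R}\ne0$.
These spaces have dimension at most $R$, so $\mathcal F_j=\mathcal F_{j+1}$
for some $j$ with $2R\le j\le3R$.

Differentiation along $Z$ takes $\mathcal F_j$ into $\mathcal F_{j+1}$, so
$\mathcal F_j$ defines a nonzero horizontal subbundle on the normalization
of $Z$. Its fibers are stable under monodromy, and hence under $G$. As $G$
is transitive on $O$, the functions in a fiber have no common zero. Choose a
basis of $\mathcal F_j$ from among the $\partial^ks$ with $|k|\le j$, and a
maximal minor $\Omega$ of this basis which is not identically zero on $Z$.
Then $\Omega$ is small. If $\Omega(x)$ were nonzero, the basis would span a
fiber over $x$, and so would not vanish at $v$. Therefore $\Omega(x)=0$,
which proves the claim.

Starting from $Z=B$ and using the claim at most twice, we reach a small
variety $Z$ through $x$ which is either a point or a curve whose monodromy
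is not dense. In both cases $y\notin Z$. Choose a small polynomial $g$ which
vanishes on $Z$ but not at $y$. At the places of $S$ the Schwarz lemma gives
$$
|g(y)|=|g(y)-g(x)|\le c_p^{\deg g}\,\|g\|\,|t(x)|^{1/2},
$$
with an extra factor of 2 if $p=\infty$. The product formula for $g(y)$ now
gives $m(S)\le\lambda^{O(1)}(1+h(P))$. This proves theorem \ref{gcd}.

\section{Heights on moduli spaces of K3 surfaces}

In this section we prove theorems \ref{ht} and \ref{zp}. We begin with the
facts we need about the Kuga--Satake construction
\cite[sections 3 and 5]{MP}.

There is a polarized abelian scheme $A\to M$, defined over $\Q$, whose
rational homology $H$ is the Clifford algebra $\Cl(L\otimes\Q)$ with
$GSpin(L)$ acting on the left. The Hodge decomposition of $H_x\otimes\C$
consists of the right ideals generated by the two isotropic lines
$V_x^{1,-1}$ and $V_x^{-1,1}$. Right multiplication gives an action of
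$\Cl(L)$ on $A$. Left multiplication embeds $V$ in $\End(H)$ as a space of
self adjoint operators, and $(a,a')=2^{-n-2}\Tr(aa')$ on $V$. The de Rham
bundle $V_{dR}$ and the $\Z_\ell$-sheaves $V_\ell\subset\End(T_\ell A)$ are
defined over $\Q$, and Galois groups act on Tate modules through
$GSpin(L)$. The lattice $\Lambda_x$ consists of the endomorphisms of $A_x$
that lie in $V$, and this condition can be tested in any realization. In
particular an automorphism $\sigma$ of $\Qb$ gives an isometry
$v\mapsto v^\sigma$ from $\Lambda_x$ to $\Lambda_{x^\sigma}$. Conjugates of
generic curves are generic, as this can be read off from $V_\ell$.

Let $C$ and $y$ be as in theorem \ref{ht}. We may enlarge $K$, replace $C$
by a finite cover and $y$ by a point above it, and remove finitely many
points other than $y$. So we may assume that $V_{dR}$ has an orthonormal
frame which makes $(C,y)$ a chart. By Gabber's lemma \cite{De} and
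resolution of arithmetic surfaces, we may also assume that $A$ and its dual
extend to semiabelian schemes $\mathcal G$ and $\mathcal G'$ over a regular
projective model $\mathcal C$ of the completion of $C$. For $x\in C(\Qb)$ we
write $d=[K(x):K]$ and $h=\max(2,h(x))$. Implied constants and exponents $c$
never depend on $x$.

\begin{lemma}\label{size}
The lattice $\Lambda_x$ has a basis of vectors $v$ with $(v,v)\ll(dh)^c$.
These are defined over a field of degree $O(d)$, and their coordinates in
the frame of $V_{dR}$ have height $O(h+\log d)$.
\end{lemma}

{\bf Proof.} All endomorphisms of $A_x$ are defined over the field of its
3-torsion, and the Faltings height of $A_x$ is $O(h)$. Masser and W\"ustholz
\cite{MW} bound the discriminant of $\End(A_x)$ for the Rosati form by a
polynomial in the Faltings height and the degree of this field. The form is
positive definite with bounded denominators, so by Minkowski's theorem
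$\End(A_x)$ has a basis of norm $\ll(dh)^c$. The orthogonal projection
$\End(H)\to V$ is a morphism of Hodge structures with fixed denominators.
Applying it, we get vectors of norm $\ll(dh)^c$ spanning a sublattice of
finite index in $\Lambda_x$, and hence a basis with a bound of the same
kind.

To bound denominators we extend $H^1_{dR}(A)$ to $\mathcal C$. On a smooth
group scheme with connected fibers over a regular base, vertical divisors
come from the base. So line bundles on the generic fiber which are
rigidified along the zero section extend uniquely, and so do isomorphisms
between them. The Poincar\'e biextension therefore extends to a biextension
$\mathcal P$ of $\mathcal G\times\mathcal G'$. Let $\mathcal E$ be the
smooth group scheme of points $a\in\mathcal G'$ together with a
trivialization of $\mathcal P_a$ on the first infinitesimal neighborhood of
$0\in\mathcal G$, extending the one at 0. Over $C$ this is the universal
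vector extension of the dual of $A$, so $\Lie\mathcal E$ is a vector bundle
extending $H^1_{dR}(A)$ \cite[chapter I]{MM}.

Now regard $x$ as a point of $\mathcal C$ over a ring of integers. An
endomorphism $v$ of $A_x$ and its dual $v^t$ extend to $x^*\mathcal G$ and
$x^*\mathcal G'$, and the isomorphism
$(v\times1)^*\mathcal P\cong(1\times v^t)^*\mathcal P$ extends as well. So
$v$ preserves $x^*\Lie\mathcal E$. At finite places, the logarithms of the
absolute values of the coordinates of $v$ are therefore at most the local
heights of $x$ for a fixed effective divisor on $\mathcal C$.

At an infinite place $v$ has Hodge norm $(v,v)^{1/2}$. The Hodge norms of
the coordinate forms grow at most like a power of a local parameter at each
puncture of $C$, by the regularity of the connection and \cite{Sch}. Summing
over all places gives $h(v)\ll h+\log(v,v)$. This proves lemma \ref{size}.

\medskip
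We will apply theorem \ref{gcd} to $C\times C^\sigma$, where
$(C^\sigma,y^\sigma)$ is one of the finitely many conjugates of our chart.
Call an irreducible curve $\Gamma\subset C\times C^\sigma$ over $\Qb$
\emph{exceptional} if it contains $(y,y^\sigma)$, dominates both factors,
and does not have dense monodromy in $SO_{n+2}^2$. We write $V,A$ and
$V',A'$ for the pullbacks from the two factors.

\begin{lemma}\label{exc}
There are only finitely many exceptional curves. Each has a smooth finite
cover $\tilde\Gamma$ with a horizontal isometry $\psi:V_{dR}\to V'_{dR}$,
defined over $\Qb$, such that $\sqrt\mu\,\psi$ is an isomorphism of rational
variations of Hodge structure for some $\mu\in\Q^*$. If $\psi$ is itself
rational, then each of $\pm\psi$ is conjugation by a quasi-isogeny
$\Psi:A\to A'$ over $\tilde\Gamma$.
\end{lemma}

{\bf Proof.} Pass to a cover on which the algebraic monodromy group is
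connected. As $n\ge3$, the Lie algebras $\mathfrak{so}(V)$ and
$\mathfrak{so}(V')$ are absolutely simple. By Goursat's lemma the Lie
algebra of the monodromy group is the graph of an isomorphism between them.
This isomorphism spans the space of horizontal maps, so it preserves Hodge
structures by the theorem of the fixed part \cite{Sch}. It therefore matches
the elements which act as $j$ on the parts of type $(j,-j)$. This rules out
triality when $n=6$, because such an element has eigenvalues $\pm1/2$ on a
half spin representation. Hence the local systems $V$ and $V'$ are
isomorphic over $\C$. The horizontal maps between them form a line defined
over $\Q$. A rational generator preserves Hodge structures, again by the
theorem of the fixed part, and it multiplies the quadratic form by some
$\mu$. Dividing by $\sqrt\mu$ gives $\psi$.

Transporting the line $V^{1,-1}$ to $y$ gives a germ of a curve
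$\mathfrak c$ in the quadric in $\mathbb P(V_{dR,y})$. It is Zariski dense
in the quadric, since its closure is stable under monodromy. The stabilizer
of $\mathfrak c$ in the orthogonal group is algebraic, being the
intersection of the stabilizers of its jets. If the stabilizer contained a
connected algebraic group of dimension 1, then $\mathfrak c$ would lie in
the fixed locus of this group or in the closure of one orbit. So the
stabilizer is finite.

It follows that only finitely many isometries $g$ take $\mathfrak c$ to the
corresponding germ at $y^\sigma$, and these are defined over $\Qb$. The
value of $\psi$ at a point over $(y,y^\sigma)$ is one of them. As the
connections have regular singularities, $\psi$ is algebraic and defined over
$\Qb$. For each $g$, the pairs near $(y,y^\sigma)$ whose periods correspond
under $g$ form a proper analytic germ. This contains only finitely many
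branches of curves, so there are finitely many $\Gamma$.

Finally, a rational Hodge isometry induces an isomorphism of Clifford
algebras, and so locally a map $H\to H'$. This map preserves Hodge
structures and intertwines the left multiplications. It commutes with
monodromy up to sign, so on a further cover of degree at most 2 it comes
from a quasi-isogeny. This proves lemma \ref{exc}.

\begin{lemma}\label{pos}
Let $\ell$ be a prime which is large in terms of $n$. Let $U$ and $U'$ be
subspaces of a nondegenerate quadratic space of dimension $n+2$ over
$\F_\ell$. Suppose that their dimensions are at least $2$ and add up to
$n+1$, and that $U'$ is nondegenerate. Then $gU+U'$ is a degenerate
hyperplane for some $g\in Spin(\F_\ell)$.
\end{lemma}

{\bf Proof.} Put $E=U^\perp$ and $E'=U'^\perp$. We want $gE\cap E'$ to be an
isotropic line. It is enough to find such a $g$ in the orthogonal group,
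since its determinant and spinor norm can be corrected by an isometry of
$E'$. Both $E$ and $E'$ have dimension at least 3, so they contain nonzero
isotropic vectors. By Witt's theorem we may assume that they share one, say
$e$. Let $Q$ be its stabilizer in $SO$, which is a connected group.

Over $\overline\F_\ell$, a general subspace $E''\ni e$ of the same dimension
as $E'$ is nondegenerate and meets $E$ only in the line of $e$. Some element
of $Q$ takes $E''$ to $E'$. So the $g\in Q$ for which $gE\cap E'$ is larger
than this line lie on a hypersurface of $Q$, of degree bounded in terms of
$n$. This has $O(\ell^{\dim Q-1})$ points over $\F_\ell$, while $Q$ has
$\gg\ell^{\dim Q}$. This proves lemma \ref{pos}.

\medskip
We now choose the places that we will use. Put $r'=\min(r(y),n-1)$ and
$r=n+1-r'$. Both are at least 2, and the points $x$ of theorem \ref{ht} have
$r(x)\ge r$. Fix part of a basis $w_1,\dots,w_{r'}$ of $\Lambda_y$, and let
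$v_1,\dots,v_r$ be part of the basis of $\Lambda_x$ in lemma \ref{size}. Fix
an odd prime $\ell$, large enough for lemma \ref{pos}, such that
\begin{itemize}
\item $V_\ell$ and the $\Z_\ell$-span of the $w_j$ are unimodular;
\item $A_y$ has good reduction at all places over $\ell$;
\item each $\Psi$ of lemma \ref{exc} is an isomorphism on $T_\ell$;
\item the monodromy group of $C$ maps onto $Spin(\F_\ell)$.
\end{itemize}
The last condition holds for all large $\ell$ by strong approximation
\cite{MVW}.

Let $\hat C\to C$ be a connected finite \'etale cover on which $A[\ell]$ is
constant, and fix $\hat y$ over $y$. Then $V_\ell/\ell$ is constant on
$\hat C$. By lemma \ref{pos} we can choose $\hat x$ over $x$ so that the
$v_i$ at $\hat x$ and the $w_j$ at $\hat y$ span a degenerate hyperplane in
it.

We regard $(\hat C,\hat y)$ as a chart with the same coordinate $t$, and use
common radii $\eta_p$ for $C$, $\hat C$ and their conjugates. We take them
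so small that at each finite place the whole disc $|t|<\eta_p$ has the same
reduction on $\mathcal C$ as $y$. Assume that $x\ne y$, and let $S_x$ be the
set of places where $\hat x$ is near $\hat y$. At these places $x$ is near
$y$, and \eqref{total} for $\hat C$ gives
\begin{equation}\label{lower}
h\ll m(S_x)+\log2d.
\end{equation}
From now on we write $Y$ for $Y(t(x))$.

\begin{lemma}\label{loc}
At each place of $S_x$ the numbers $(Y^{-1}v_i,w_j)$ are rational, of height
$O(\log dh)$. If the place lies over a prime $p$, then $A_x$ and $A_y$ have
the same good reduction $\bar A$ over $\overline\F_p$. If also $p\ne\ell$,
then the reductions $\bar v_i$ and $\bar w_j$ lie in
$V_{\ell,y}\subset\End(T_\ell\bar A)$ and span a degenerate hyperplane
modulo $\ell$.
\end{lemma}

{\bf Proof.} At an infinite place, parallel transport preserves the integral
lattice and changes Hodge norms by a bounded factor. So the first assertion
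follows from lemma \ref{size}.

Suppose that $p\ne\ell,\infty$. A closed disc over $\C_p$ has no connected
cyclic \'etale cover of degree $\ell$, because its Picard group is trivial
and its units are $\ell$th powers. The monodromy of $T_\ell A$ on $\hat C$
is pro-$\ell$, so $T_\ell A$ is constant on a disc containing $\hat x$ and
$\hat y$. This gives an isomorphism $T_\ell A_x\cong T_\ell A_y$. It
preserves $V_\ell$, agrees modulo $\ell$ with the trivialization on
$\hat C$, and commutes with an open subgroup of the local Galois group. The
$v_i$ and $w_j$ therefore span a hyperplane of $V_{\ell,y}$ which is fixed
pointwise by an open subgroup of inertia.

An isometry which fixes a hyperplane pointwise is the identity or a
reflection. So an open subgroup of inertia acts trivially on $V_{\ell,y}$,
and hence by scalars on $T_\ell A_y$. It also acts unipotently, since the
reduction is semiabelian. It therefore acts trivially, and $A_y$ has good
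reduction. For $p=\ell$ this holds by the choice of $\ell$.

So at every finite place of $S_x$ the scheme $\mathcal G$ is abelian on our
disc, with constant reduction $\bar A$. For $p\ne\ell$ the isomorphism of
Tate modules above is the one given by reduction, which proves the last
assertion. By \cite{BO} the de Rham cohomology of each fiber over the disc
is identified with the crystalline cohomology of $\bar A$ after extending
scalars, compatibly with endomorphisms and with parallel transport. Hence
$$
(Y^{-1}v_i,w_j)=2^{-n-2}\Tr(\bar v_i\bar w_j).
$$
The trace is an integer, and it is $\ll(dh)^c$ by the positivity of the
Rosati form on $\End(\bar A)$. This proves lemma \ref{loc}.

\medskip
We now prove theorem \ref{ht}.

{\bf Proof.} We will divide $S_x$ into $O(d^3)$ sets $S$, and show that each
satisfies
\begin{equation}\label{goal}
m(S)\ll h/\lambda+\lambda^c\log dh\qquad\text{for all }\lambda\ge2.
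\end{equation}
Take $\lambda$ to be a large constant times $d^3$. Then \eqref{lower} gives
$h\ll d^{c}\log dh$, so $h$ is bounded by a power of $d$. The bound for
$\det\Lambda_x$ then follows from lemma \ref{size}. In proving \eqref{goal}
we may ignore finitely many $x$.

Let $K_x$ be a field of degree $O(d)$ over which $\hat x$, the $v_i$ and all
the fixed data are defined. We use the places of a sufficiently large Galois
extension $F$ of $\Q$ containing $K_x$. Call a prime $p$ \emph{large} if
$p>c_0d^2$, where $c_0$ is a sufficiently large constant. All the fixed
curves, maps and abelian schemes have good models at large primes, and each
$\Psi^{\pm1}$ is integral there.

We first take the places of $S_x$ which do not lie over large primes, and
group them according to $p$ and their restriction to $K_x$. There are
$O(d^3)$ groups. On each of them $(Y^{-1}v_1,w_1)$ is a single rational
number of height $O(\log dh)$. Theorem \ref{gcd} with $b=1$, applied to
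$v_1/\sqrt{(v_1,v_1)}$, gives \eqref{goal}.

For each large $p$ fix an automorphism $\sigma_p$ of $\Qb_p$ over $\Q_p$
which induces the $p$th power map on the residue field. For a place $\iota$
over $p$ we have $\sigma_p\iota=\iota\sigma$ for some
$\sigma\in\operatorname{Gal}(F/\Q)$. We group the remaining places of $S_x$
by the restriction of $\sigma$ to $K_x$, which gives $O(d)$ groups. Let $S$
be one of them. The numbers in lemma \ref{loc} are rational and $\sigma_p$
is an isometry. So at every place of $S$ the point $x^\sigma$ is near
$y^\sigma$, with $|t(x)^\sigma|=|t(x)|$, and
\begin{equation}\label{rel}
(Y^{-1}v_i,w_j)=\bigl((Y^\sigma)^{-1}v_i^\sigma,w_j^\sigma\bigr)
\qquad\text{for all }i,j.
\end{equation}
Here $Y^\sigma$ is parallel transport from $y^\sigma$ to $x^\sigma$. If
$(x,x^\sigma)$ lies on no exceptional curve, we apply theorem \ref{gcd} with
$b=2$ to the pair $(v_1,v_1^\sigma)/\sqrt{(v_1,v_1)}$ and get \eqref{goal}.

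Suppose that $(x,x^\sigma)$ lies on an exceptional curve $\Gamma$, and lift
it to $\tilde x\in\tilde\Gamma$. At each place of $S$ the point $\tilde x$
has the same reduction as one of the finitely many points $\tilde y$ over
$(y,y^\sigma)$. After subdividing $S$ we may assume that $\tilde y$ is always
the same. We use a fixed chart on $\tilde\Gamma$ at $\tilde y$, with
coordinate $\tilde t$ and with the connection pulled back from $C$. As
$\tilde x$ has degree $O(d^2)$ and $p$ is large, $\tilde x$ is near
$\tilde y$. Also $|t(x)|$ is a fixed power of $|\tilde t(\tilde x)|$, so we
may compute $m(S)$ in this chart. Put $v_i'=\psi^{-1}v_i^\sigma$ and
$w_j'=\psi^{-1}w_j^\sigma$. Since $\psi$ is a horizontal isometry,
\eqref{rel} becomes
\begin{equation}\label{rel2}
(Y^{-1}v_i,w_j)=(Y^{-1}v_i',w_j').
\end{equation}

Assume first that $v_i\otimes w_j\ne v_i'\otimes w_j'$ for some $i$ and $j$.
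The vector $v_i'$ has the same norm as $v_i$, and a fixed multiple of it
lies in the positive definite lattice $\Lambda_x$. So the span of $v_i$ and
$v_i'$ has an orthonormal basis of height $O(h+\log d)$, in which $v_i$ and
$v_i'$ have coordinates of height $O(\log dh)$. Equation \eqref{rel2} says
that a nonzero linear form $P$, of height $O(\log dh)$, vanishes on the
transport of this basis. The form $P$ is not identically zero on $O$,
because $SO_{n+2}$ spans the algebra of all matrices. Theorem \ref{gcd} with
$b=1$ again gives \eqref{goal}.

The remaining case is that $v_i\otimes w_j=v_i'\otimes w_j'$ for all $i$ and
$j$. We show that $S$ is then empty. We have $v_i'=\epsilon v_i$ and
$w_j'=\epsilon^{-1}w_j$ for a single scalar $\epsilon$, and comparing norms
gives $\epsilon=\pm1$. After changing the sign of $\psi$ we may assume that
$\psi v_i=v_i^\sigma$ and $\psi w_j=w_j^\sigma$. In particular $\psi$ takes a
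nonzero rational vector to a rational vector. So it is rational, and is
conjugation by one of the quasi-isogenies $\Psi$.

Take a place in $S$. The common reduction of $A_{x^\sigma}$ and
$A_{y^\sigma}$ is the Frobenius twist $\bar A^{(p)}$. The Frobenius isogeny
$\Phi:\bar A\to\bar A^{(p)}$ conjugates $\bar v_i$ and $\bar w_j$ into the
reductions of $v_i^\sigma$ and $w_j^\sigma$. The quasi-isogenies
$\Psi_{\tilde x}$ and $\Psi_{\tilde y}$ have a common reduction $\bar\Psi$,
which does the same. Hence
$$
\beta=\bar\Psi^{-1}\Phi\in\End(\bar A)\otimes\Z_{(p)}
$$
commutes with all the $\bar v_i$ and $\bar w_j$. On Tate modules $\Phi$ is
the map induced by $\sigma_p$, so it preserves $V_\ell$. Conjugation by
$\beta$ is therefore an isometry of the unimodular $\Z_\ell$-lattice
$V_{\ell,y}$, and it fixes a hyperplane pointwise. It is not a reflection.
For a reflection would split the lattice into two orthogonal eigenlattices,
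as $\ell$ is odd, whereas our hyperplane is degenerate modulo $\ell$. So
$\beta$ commutes with all of $V_{\ell,y}$.

An operator on a Clifford algebra which commutes with the left
multiplications is a right multiplication. As $\End(\bar A)\otimes\Q_\ell$
acts faithfully on the rational Tate module, it follows that
$\beta\in\Cl(L)\otimes\Q$. Write $\beta=p^k\beta_0$, where
$\beta_0\in\Cl(L)\otimes\Z_{(p)}$ is not divisible by $p$. The degree of
$\Phi$ is $p^{\dim\bar A}$, so $\Phi$ is not divisible by $p$, and $k\le0$.
Since $\Phi$ kills $\Lie\bar A$, so does $\beta_0=p^{-k}\beta$.

On the other hand $\Cl(L)\otimes\C$ acts faithfully on $\Lie A_y$. Indeed
this module is the right ideal generated by a nonzero vector of
$L\otimes\C$, and such a vector generates the unit ideal as a two sided
ideal. As $y$ is fixed, $\Cl(L)\otimes\overline\F_p$ acts faithfully on
$\Lie\bar A$ for all large $p$. This is a contradiction, so $S$ is empty.
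This proves theorem \ref{ht}.

\medskip
We now prove theorem \ref{zp}. We use the following form of the Pila--Wilkie
theorem \cite[Corollary 7.2]{HP}. Let $Z\subset\mathbb R^a\times\mathbb R^b$
be definable in an o-minimal structure, and let $\epsilon>0$. Suppose that
the points of $Z$ whose first component is rational of multiplicative height
at most $T$ have more than $c(Z,\epsilon)T^\epsilon$ different second
components. Then $Z$ contains a continuous path whose first component is
semialgebraic and whose second component is not constant.

{\bf Proof.} The second assertion of the theorem follows from the first, by
taking $y$ to be any point with $r(y)>n/2$. Suppose that the first assertion
fails. If $r(y)\le1$, then the infinitely many points $x$ all have $r(x)=n$,
and we replace $y$ by one of them. So we may assume that $r(y)\ge2$.

Assume first that the closure of the image of $C$ in $M$ is defined over
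$\Qb$, and replace $C$ by its normalization. Special subvarieties are
defined over $\Qb$, so $y$ and the points $x$ are algebraic. By theorem
\ref{ht} and Northcott's theorem, the degrees $d$ of the points $x$ are
unbounded. By lemma \ref{size}, each of the $d$ conjugates of $x$ in $C(\C)$
has two independent integral Hodge classes of norm $\ll d^c$.

Cover $C(\C)$ by finitely many discs and by finitely many sectors at the
punctures, and choose a flat integral basis of $V$ on each. By the nilpotent
orbit theorem, the period map $\omega$ to the quadric is definable in
$\mathbb R_{an,\exp}$ on each of these sets. On a sector with parameter $q$,
the flat norm and the Hodge norm differ by a factor of at most a power of
$\log1/|q|$ \cite{Sch}. At a conjugate of $x$ we have $\log1/|q|\ll dh$. So
the two classes have integer coordinates $\ll d^c$.

One of the sets contains $\gg d$ conjugates. Let $Z$ consist of the pairs of
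independent real vectors $a_1,a_2$ together with a point $x$ of this set at
which $\omega(x)$ is orthogonal to both. For large $d$ we get a path in $Z$
as above. Its pairs $(a_1,a_2)$ span nondegenerate planes and lie on a
complex algebraic variety of dimension at most 1. The orthogonal complement
of a nondegenerate plane meets the quadric in dimension $n-2$. So $\omega$
maps a nonconstant path into an algebraic variety of dimension at most
$n-1$. By analytic continuation the whole image of $\omega$ lies in this
variety. This is impossible, as that image is Zariski dense in the quadric,
which has dimension $n$.

Now assume that the closure of the image of $C$ is not defined over $\Qb$.
(See \cite{Gen} for a general reduction of this kind.) The smallest
subvariety $B\subset M$ over $\Qb$ which contains it is Hodge generic and has
dimension at least 2. Spread $C$ out to a family of curves over a variety
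over $\Qb$. The total space dominates $B$, and the points $x$ spread out to
infinitely many divisors in it. All but finitely many of these meet the open
set on which the map to $B$ has fibers of the generic dimension. Their
images are then divisors in $B$, with Zariski dense union. Each has positive
dimension and lies in a special subvariety of codimension at least 2, so it
is atypical. But when the generic adjoint Mumford--Tate group is simple, the
atypical special subvarieties of positive dimension are not Zariski dense
\cite[Theorem 3.1]{BKU}. This proves theorem \ref{zp}, and hence theorem
\ref{k3}.

\section{Some examples}

In this section we apply the theorems to some particular families and test
their hypotheses.

{\bf Example 4.1.} A Lefschetz pencil of quartic surfaces has $\rho=1$ and
Zariski dense monodromy. So only finitely many of its smooth members have
Picard number 11 or more. If it contains the Fermat quartic, which has
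Picard number 20, then only finitely many have Picard number 3 or more. In
the same way, theorem \ref{zp} with $n=20$ shows that a Lefschetz pencil of
cubic fourfolds has only finitely many smooth members with 11 or more
independent primitive Hodge classes.

{\bf Example 4.2.} The boundary of the Baily--Borel compactification of $M$
has dimension at most 1. Choose a point $y$ with $r(y)\ge n-1$, and cut its
component by $n-1$ general hypersurfaces of large degree through $y$. The
result is a complete curve in $M$, which is generic by the Lefschetz
theorem. It has only finitely many points with $r(x)\ge2$, while the points
with $r(x)=1$ are dense. So in every degree the moduli space of
quasipolarized K3 surfaces contains complete curves over $\Qb$ on which the
Picard number is 2 infinitely often and is larger only finitely often. If we
take $r(y)=n$, this also shows that the condition $r(x)\ge2$ in theorem
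\ref{zp} is needed.

{\bf Example 4.3.} Consider the complete families of Kummer surfaces in
\cite[section 3]{BKPS}, built from a Hodge generic curve of abelian
surfaces. Here $\rho=17$, and only finitely many fibers have Picard number
19 or 20. These come from abelian surfaces which have quaternionic
multiplication or are isogenous to the square of an elliptic curve. In this
case theorem \ref{zp} recovers the finiteness of such points proved in
\cite{O1,O2}.

{\bf Example 4.4.} If $\rho=19$ then the fibers of Picard number 20 are
dense, so theorem \ref{k3} needs some bound on $\rho$.

For the condition on endomorphisms, let $E$ be the field of fifth roots of
unity. Take a hermitian form on $E^2$ with signatures $(1,1)$ and $(0,2)$. A
multiple of its trace form gives an even lattice of signature $(2,6)$, and
every such lattice embeds primitively in the K3 lattice. The periods
compatible with the action of $E$ form a disc, which gives a non isotrivial
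family with $\rho=14$. For a dense set of points of the disc the period is
orthogonal to an $E$-line. The Picard number there is at least 18, which is
greater than $10+\rho/2$.

{\bf Remark.} The inequality $r(x)+r(y)>n$ enters the proof of theorem
\ref{ht} because an isometry which fixes a hyperplane is the identity or a
reflection. If $r(x)+r(y)\le n$, the isometries fixing both lattices form a
group of positive dimension, and nothing in our argument prevents Frobenius
from lying in it. If $C$, $x$, $y$ and their Hodge classes are all defined
over $\Q$, the relation \eqref{rel} is then a tautology and gives no
contradiction. So the remaining jumps seem to need a different idea.

\end{document}
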